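# Global well-posedness for quasilinear singular SPDEs in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider scalar, uniformly parabolic, quasilinear SPDEs in any dimension, driven by a subcritical noise with a spectral gap. We prove a Krylov–Safonov estimate for large solutions of the renormalised equation, uniformly in the regularisation. We deduce that the renormalised solutions converge for all times. This holds on the torus for the quasilinear generalised KPZ equation, and on all of $\mathbb R^d$ when there is no quadratic gradient term. The proof includes the stochastic estimates and otherwise uses only classical parabolic theory.

## 1. Introduction

### Setting and result

We study
$$\partial_tu=A(u):\nabla^2u+B(u):\nabla u\otimes\nabla u+b_1(u)\cdot\nabla u+b_0(u)+\sigma(u)\cdot\xi \tag{1.1}$$
on $[0,\infty)\times\mathbb R^d$. The coefficients are smooth and bounded together with all derivatives, and the symmetric matrix $A$ is uniformly positive definite. Write
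$$\mathcal N[u]=\partial_tu-A(u):\nabla^2u-B(u):\nabla u\otimes\nabla u .$$

For $z=(t,x)$ put $|z|=\max(|t|^{1/2},|x|)$, $rz=(r^2t,rx)$ and $f^{z,r}(y)=f(z+ry)$. Let $Q_r(z)$ be the closed ball of radius $r$, let $Q_r^-(z)$ be its past half, and set $Q_r=Q_r(0)$. Hölder spaces of non-integer order are parabolic.

**Assumption.** The noise $\xi$ is a centred, stationary, vector-valued random distribution on $\mathbb R^{1+d}$. There are $0<\gamma<\alpha<1$ and a translation-invariant seminorm $\|\cdot\|_*$ on test functions such that
$$\|F-\mathbb EF\|_{L^p}\le C_p\big\|\,\|\partial F/\partial\xi\|_*\big\|_{L^p},\qquad \|r^{-d-2}f(r^{-1}\cdot)\|_*\le Cr^{\alpha-2}\|f\|_{C^\gamma}. \tag{1.2}$$
Here $p\ge2$, $F$ is any polynomial in $\xi$ with kernels in $C_c^\infty$, $r\le 1$, and $f$ is supported in $Q_1$.

The spectral gap assumption of Linares, Otto, Tempelmayr and Tsatsoulis [LOTT], and its $d$-dimensional version [Te], is the case where $\|\cdot\|_*$ is the parabolic $\dot H^{1-d/2-\alpha}$ norm. It implies (1.2) whenever $\alpha>\max(0,(2-d)/4)$, which is the whole range allowed by that method. Space-time white noise in $d=1$, spatial white noise in $d\le3$, and their periodic versions also satisfy (1.2).

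Let $\xi_\varepsilon$ be the mollification of $\xi$ at scale $\varepsilon\le1$ by a function $\varrho\in C_c^\infty(\mathbb R^{1+d})$ of integral one. The renormalised equation is
$$\mathcal N[u]=\sigma(u)\cdot\xi_\varepsilon+(b_0-h_0^\varepsilon)(u)+(b_1-h_1^\varepsilon)(u)\cdot\nabla u,\qquad u(0,\cdot)=u_0. \tag{1.3}$$
By a solution $u_\varepsilon$ we mean a classical solution, continuous up to $t=0$, that is $O(1+|x|^{1/2})$ on bounded time intervals. Such solutions exist almost surely: cut off the noise in space, use the barriers $\pm(1+t)(R^2+|x|^2)^{1/4}$, and apply the local estimates of [LSU]. We fix any measurable choice.

**Theorem 1.** *There are deterministic functions $h_0^\varepsilon,h_1^\varepsilon\in C_b^\infty$, whose values at $v$ depend on the coefficients only through finitely many derivatives at $v$, with the following properties. Let $u_0$ be bounded and $\beta$-Hölder for some $\beta\in(0,1)$.*

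*(a) For all $T,\nu>0$, the random variable $\sup_{t\le T,\,x}(1+|x|)^{-\nu}|u_\varepsilon(t,x)|$ is bounded in every $L^p$, uniformly in $\varepsilon$.*

*(b) The family $(u_\varepsilon)$ is tight in $C([0,\infty)\times\mathbb R^d)$. For $s<\alpha$ and compact $K\subset(0,\infty)\times\mathbb R^d$, the norms $\|u_\varepsilon\|_{C^s(K)}$ are bounded in probability, and in every $L^p$ if $B=0$.*

*(c) Suppose that $B=0$, or that $\xi$ is $1$-periodic in space. Then $u_\varepsilon$ converges to a limit $u$ in $L^p(\Omega;C(K))$, for every $p<\infty$ and compact $K\subset[0,\infty)\times\mathbb R^d$. For some $c>0$, $\varepsilon^{-c}\|u_\varepsilon-u\|_{C(K)}\to0$ in probability. The limit does not depend on $\varrho$. The map $u_0\mapsto u$ is order preserving, and it is continuous in probability under uniform convergence with bounded $C^\beta$ norms.*

### Previous results

- **Quasilinear equations, local theory.** See [OW, GH]. Local well-posedness with local counterterms for the one-dimensional quasilinear generalised KPZ equation, in the full subcritical regime, is due to [BGN, BD].
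- **Quasilinear equations, a priori bounds.** For $\partial_tu=a(u)\Delta u+\xi$, Otto, Sauer, Smith and Weber [OSSW] proved an interior Hölder estimate from the model constructed in [LOTT]. It requires $\|u\|_\infty$ to be small.
- **Quasilinear equations, global theory.** Global results were known in special one-dimensional cases: for space-time white noise by reduction to Itô calculus [BGN], and for certain equations with spatial noise [FX].
- **Semilinear equations on the torus.** Non-explosion in the full subcritical regime was recently proved for the generalised parabolic Anderson model (gPAM) by Esquivel and Schwarzfischer [ES], and for the generalised KPZ equation by Sauer and Steele [SS].
- **Infinite volume.** For nonlinear gPAM the best result is that of Shen, Zhu and Zhu [SZZ]. It covers $d=2$ and $\alpha>3-\sqrt5\approx0.76$.

Theorem 1 gives Hölder estimates without smallness, and global solutions, for general quasilinear equations with matrix-valued $A$. In particular it solves the equation of [LOTT] on the whole space, for all times and for large data. The infinite-volume statement is new even for $A=\mathrm{Id}$, for example for gPAM with white noise on $\mathbb R^3$.

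For $B\neq0$ and non-periodic noise we prove tightness but not uniqueness of the limit. Our counterterms are normalised at scale one, whereas those of [LOTT] are normalised at infinity.

### Method

We construct formal power series solutions around smooth profiles, together with an exact identity relating two scales (Section 2). This identity turns the stochastic estimates into contraction arguments (Section 3). Truncated formal solutions then serve as test functions. As a result, solutions of (1.3) satisfy the viscosity inequalities of the *deterministic* equation $\mathcal N[u]=0$, up to errors that are uniform in $\varepsilon$ (Section 4). The rest follows from the maximum principle.

Pairing a spectral gap with a normalisation of expectations is the idea of [LOTT]. The scale-by-scale viewpoint comes from [Ku, Du]. Perturbed test functions go back to Evans [Ev]; see [V] for test functions adapted to singular HJB equations. Comparison was used for supremum bounds in [ES]. We also use Simon's blow-up argument [Si] and exponential weights as in [HL].

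Besides Schauder estimates for constant-coefficient heat operators, we need one classical fact. Let $\mathcal M^\pm$ be the Pucci operators with the ellipticity bounds of $A$.

**(L)** *There is $\gamma_0>0$ with the following property. A continuous viscosity solution on $\mathbb R^{1+d}$ of*
$$\mathcal M^-(\nabla^2f)-\bar B|\nabla f|^2\le\partial_tf\le\mathcal M^+(\nabla^2f)+\bar B|\nabla f|^2$$
*is constant if it is bounded, or if $\bar B=0$ and $|f(z)|\le C(1+|z|)^s$ with $s<\gamma_0$.*

The second case follows from the Krylov–Safonov Hölder estimate [Wa, IS]. In the first case, apply the weak Harnack inequality to $1-e^{-\mu(f-\inf f)}$ and $1-e^{-\mu(\sup f-f)}$. For large $\mu$ these are supersolutions without the gradient term.

## 2. Formal solutions

Put $n_i=\lfloor(2-i)/\alpha\rfloor$ for $i=0,1$. Lowering $\alpha$ by an arbitrarily small amount preserves (1.2) and the $n_i$. We may therefore assume that $n\alpha+i<2$ for $n\le n_i$, and $n\alpha+i>2$ otherwise. Scales $r,\theta\le1$ are always dyadic.

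We write $b_i-h_i^\varepsilon=\sum_{n=1}^{n_i}c_{n,i}$, with $c_{n,i}$ chosen below and $c_{n,i}=0$ for $n>n_i$. Given $(z,r)$, let $\xi_{z,r}=r^{2-\alpha}\xi_\varepsilon^{z,r}$ and
$$\mathcal E_\lambda[U]=\mathcal N[U]-\lambda\sigma(U)\cdot\xi_{z,r}-\sum_n\lambda^n\big(r^{2-n\alpha}c_{n,0}(U)+r^{1-n\alpha}c_{n,1}(U)\cdot\nabla U\big).$$
Equation (1.3) says that $\mathcal E_\lambda[u^{z,r}]=0$ for $\lambda=r^\alpha$.

Let $Q^{(n)}=Q_{2+2^{-n}}$. For $n\ge1$ fix cutoffs $\eta_n$, equal to $1$ on $Q^{(n)}$ and supported in the interior of $Q^{(n-1)}$. Let $\eta_0$ equal $1$ on $Q_3$ and be supported in the interior of $Q_4$.

For a *profile* $\varphi\in C^\infty(Q_4)$, let $L_\varphi$ be the linearisation of $\mathcal N$ at $\varphi(0)+\eta_0(\varphi-\varphi(0))$. Let $G_\varphi$ be its forward solution operator on $\mathbb R^{1+d}$. For a constant $v$ we have $L_v=\partial_t-A(v):\nabla^2$. Writing $[\lambda^n]$ for the coefficient of $\lambda^n$, define recursively
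$$R_n(\varphi)=-[\lambda^n]\,\mathcal E_\lambda\Big[\varphi+\sum_{1\le j<n}\lambda^jw_j(\varphi)\Big],\qquad w_n(\varphi)=G_\varphi(\eta_nR_n(\varphi)).$$
The formal series $\Phi(\varphi,\lambda)=\varphi+\sum_{n\ge1}\lambda^nw_n(\varphi)$ satisfies
$$\mathcal E_\lambda[\Phi(\varphi,\lambda)]=\mathcal N[\varphi]\mod\lambda^{n+1}\quad\text{on }Q^{(n)}. \tag{2.1}$$
We will only estimate the *Taylor coefficients* $D^kw_n(v)[\varphi_1,\dots,\varphi_k]$ at constant profiles $v\in\mathbb R$. Note that $\partial_vD^kw_n(v)=D^{k+1}w_n(v)[1,\dots]$.

**Counterterms.** Fix $\omega\in C_c^\infty(Q_1)$, even in $x$, with $\int\omega=1$. At scale $r=1$ we require
$$\begin{aligned}\mathbb E\langle R_n(v),\omega\rangle&=\mathbf 1_{n=n_0}\,b_0(v)&&(n\le n_0),\\ \mathbb E\big(\langle DR_n(v)[x],\omega\rangle-\langle DR_n(v)[1],x\omega\rangle\big)&=\mathbf 1_{n=n_1}\,b_1(v)&&(n\le n_1).\end{aligned} \tag{2.2}$$
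The left sides equal $c_{n,0}(v)$ and $c_{n,1}(v)$ respectively, plus terms involving only the $c_{j,i}$ with $j<n$. So (2.2) defines $c_{n,i}\in C_b^\infty$ recursively, with the locality claimed in Theorem 1.

**Change of scale.** Given $y$ and $\theta$, write $f^\theta=f^{y,\theta}$, and mark objects built at $(z+ry,\theta r)$ by a prime. Then
$$\theta^2\mathcal E_\lambda[U]^\theta=\mathcal E'_{\theta^\alpha\lambda}[U^\theta].$$
Let $Q_{(j)}=Q_{1+2^{-j}}$. Fix cutoffs $\chi_j$, equal to $1$ on $Q_{(j)}$ and supported in the interior of $Q_{(j-1)}$. Put $\psi_0=\varphi^\theta$ and $\psi_{<j}=\sum_{i<j}\lambda^i\psi_i$, and define
$$V_j=[\lambda^j]\sum_{1\le i<j}(\theta^\alpha\lambda)^iw_i'(\psi_{<j}),\qquad \hat\psi_j=w_j(\varphi)^\theta-\theta^{j\alpha}w_j'(\varphi^\theta)-V_j,\qquad\psi_j=\chi_j\hat\psi_j. \tag{2.3}$$

**Lemma 2.** *Suppose $Q_{4\theta}(y)\subset Q^{(n-1)}$. Then for $1\le j<n$,*
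$$\Phi(\varphi,\lambda)^\theta=\Phi'(\psi_{<j+1},\theta^\alpha\lambda),\quad \mathcal N[\psi_{<j+1}]=\mathcal N[\varphi^\theta]\mod\lambda^{j+1}\quad\text{on }Q_{(j)}, \tag{2.4}$$
$$L_{\varphi^\theta}\hat\psi_j=-[\lambda^j]\mathcal N[\psi_{<j}]\quad\text{on }Q_{(j-1)}. \tag{2.5}$$
*Moreover,*
$$\theta^2R_n(\varphi)^\theta=\theta^{n\alpha}R_n'(\varphi^\theta)+L_{\varphi^\theta}V_n-[\lambda^n]\mathcal N[\psi_{<n}]\quad\text{on }Q_1. \tag{2.6}$$

*Proof.* Statement (2.4) is trivial for $j=0$. If it holds for $j-1$, where $j\le n$, then on $Q_{(j-1)}$
$$\Big(\varphi+\sum_{1\le i<j}\lambda^iw_i\Big)^\theta=\Phi'(\psi_{<j},\theta^\alpha\lambda)-\lambda^j\big(\theta^{j\alpha}w_j'(\varphi^\theta)+V_j\big)\mod\lambda^{j+1}.$$
Apply $\mathcal E'_{\theta^\alpha\lambda}$, use (2.1) for $\Phi'$, and take the coefficient of $\lambda^j$. This gives (2.6) with $j$ in place of $n$, on $Q_{(j-1)}$. If $j<n$, then $\theta^2R_j^\theta=L_{\varphi^\theta}w_j^\theta$ there, which gives (2.5). Since $\psi_j=\hat\psi_j$ on $Q_{(j)}$, (2.4) follows for $j$. ∎

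## 3. Stochastic estimates

Fix $\gamma'\in(\gamma,\alpha)$. Fix $\delta>0$ smaller than $\gamma'-\gamma$, than $\alpha-\gamma'$, and than every $|n\alpha+i-2|$.

We treat two regularisations $(\varrho,\varepsilon)$ and $(\tilde\varrho,\tilde\varepsilon)$ at once, each with its own counterterms. Put $\bar\varepsilon=\max(\varepsilon,\tilde\varepsilon)$. Every quantity $F$ has a twin $\tilde F$, and we set
$$[F]_r=|F|+|\tilde F|+(r/\bar\varepsilon)^\delta|F-\tilde F|.$$
This is submultiplicative, and $[F]_{\theta r}\le[F]_r\le\theta^{-\delta}[F]_{\theta r}$.

With the counterterms held fixed, our random variables are polynomial functionals of $\xi_{z,r}|_{Q_4}$. The identities of Section 2 hold with any smooth field in place of $\xi_{z,r}$, so we may differentiate them in that field. Let $\partial F$ be the kernel of this derivative. Define
$$\|F\|_0=\|[F]_r\|_{L^p},\qquad\|F\|_1=\|[\partial F]_r\|_{L^p},$$
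where kernels are measured in $C^{\gamma'}$. Then
$$\|F-\mathbb EF\|_0\le C\|F\|_1. \tag{3.1}$$
Indeed, $\partial F/\partial\xi$ is a mollification of $r^{2-\alpha}r^{-d-2}\partial F(r^{-1}(\cdot-z))$. Mollification is bounded for $\|\cdot\|_*$, so (1.2) applies. For the difference term, when $\bar\varepsilon<r$, we also use that two mollifications of $f$ at scales at most $\bar\varepsilon/r$ differ in $C^\gamma$ by at most $C(\bar\varepsilon/r)^\delta\|f\|_{C^{\gamma'}}$.

For a functional of the primed noise, $\partial F(y+\theta\,\cdot)=\theta^{-\alpha-d}\partial'F$, and $\partial F$ is supported in $Q_{4\theta}(y)$. Hölder's inequality in $y$ therefore gives, for integrals over a bounded set,
$$\Big\|\int F_y\,dy\Big\|_1\le C\theta^{2-\alpha-\gamma'-\delta-(d+2)/p}\sup_y\|F_y\|_1'. \tag{3.2}$$

Call a family of random functions $f(\varphi)$ *weakly bounded* if for each $k$ there is $m$ such that, for all $p$ and all test functions $\zeta$,
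$$\sum_{l=0,1}\big\|\langle D^kf(v)[\varphi_1,\dots,\varphi_k],\zeta\rangle\big\|_l\le C\|\zeta\|_{C^m}\prod_i\|\varphi_i\|_{C^m}.$$
The bound must be uniform in $v,z,r,y,\varepsilon,\tilde\varepsilon$. The constant $C$ may depend on $p$ and $\theta$, but $m$ may not. Call $f$ *smoothly bounded* if such a bound holds, locally uniformly, for the point values of each space-time derivative. We use three rules.

**(R1)** Products of smoothly bounded families are smoothly bounded. Inserting compactly supported, smoothly bounded arguments into a derivative $D^lf$ of a weakly bounded $f$ gives a weakly bounded family. To see this, expand the arguments in Fourier series on a box containing $Q_4$. The coefficients decay faster than any power, and Hölder's inequality and the Leibniz rule apply.

**(R2)** If $\eta_nR_n$ is weakly bounded, so is $w_n$. Indeed, the Taylor coefficients of $G_\varphi$ are sums of compositions of $G_v$ with second-order operators with smooth deterministic coefficients. These can be moved onto the test function.

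**(R3)** If $f$ is weakly bounded and $L_{\varphi^\theta}f$ is smoothly bounded on an open set, then $f$ is smoothly bounded there. By induction on $k$ it suffices to treat $L_v$. Write $\chi f=G_v(\chi L_vf)+G_v([L_v,\chi]f)$ for a cutoff $\chi$. In the interior of $\{\chi=1\}$, each derivative of the last term is a pairing of $f$ with a smooth test function.

**Proposition 3.** *Every $\eta_nR_n$ is weakly bounded. The Taylor coefficients of $w_n$ are bounded in $C^{\alpha-\delta}(Q_4)$, with values measured in $\|\cdot\|_0$, by $C\prod_i\|\varphi_i\|_{C^m}$ for some $m=m(n,k)$.*

*Proof.* We use induction on $n$. Fix $k$ and put
$$T^{z,r}[\varphi_1,\dots,\varphi_k,\zeta]=\langle D^kR_n(v)[\varphi_1,\dots,\varphi_k],\eta_n\zeta\rangle.$$

*Step 1: recursion.* Let $\theta$ be small, so that Lemma 2 applies to all $y$ within distance $\theta$ of $\operatorname{supp}\eta_n$. By (2.3), (2.5) and the three rules, $\psi_1,\dots,\psi_{n-1}$ are smoothly bounded. Hence the last two terms of (2.6) are weakly bounded. Since $\langle f,\zeta\rangle=\int\langle f^{y,\theta},\omega\zeta^{y,\theta}\rangle\,dy$, we obtain in both norms
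$$T^{z,r}[\varphi_1,\dots,\zeta]=\theta^{n\alpha-2}\int T^{z+ry,\theta r}\big[\varphi_1^{y,\theta},\dots,\omega(\eta_n\zeta)^{y,\theta}\big]dy+O_\theta(1). \tag{3.3}$$
Here the arguments range over the unit ball of $C^m$, for a large $m$ independent of $\theta$. The arguments on the right are bounded in $C^m$ uniformly in $\theta$.

For fixed $\varepsilon,\tilde\varepsilon$, the coefficients of $\mathcal E_\lambda$ and their derivatives have moments bounded uniformly in $r\le1$. So all suprema below are finite.

*Step 2: fluctuations.* For $n=1$, the kernel $\partial T=\sigma^{(k)}(v)\varphi_1\cdots\varphi_k\eta_1\zeta$ is bounded and equals its twin. For $n\ge2$, (3.2) and (3.3) give
$$\sup\|T\|_1\le C\theta^{(n-1)\alpha-\gamma'-\delta-(d+2)/p}\sup\|T\|_1+C_\theta .$$
The exponent is positive for large $p$. Taking $\theta$ small bounds $\|T\|_1$, and (3.1) then bounds $\|T-\mathbb ET\|_0$.

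*Step 3: expectations.* By stationarity, $M^r=\mathbb ET^{z,r}$ does not depend on $z$. Let $\mathsf M$ be the supremum of $[M^r]_r$ over $v$, over the arguments, and over $r\in\{1,\theta,\theta^2,\dots\}$. Put $e=\theta^{n\alpha-\delta}\mathsf M+C_\theta$ and
$$\mu_0^r=M^r[1,\dots,1,\omega],\qquad\mu_1^r=M^r[x,1,\dots,1,\omega]-M^r[1,\dots,1,x\omega],$$
with $\mu_1^r=0$ if $k=0$.

In (3.3), expand each rescaled function in $C^m$ as $f^{y,\theta}=f(y)+\theta\nabla f(y)\cdot x+O(\theta^2)$, and integrate by parts in $y$. With $\pi=\varphi_1\cdots\varphi_k$, this gives
$$M^r[\varphi_1,\dots,\zeta]=\theta^{n\alpha-2}\mu_0^{\theta r}\int\pi\,\eta_n\zeta+\theta^{n\alpha-1}\mu_1^{\theta r}\cdot\int\nabla\pi\,\eta_n\zeta+O(e). \tag{3.4}$$
The error is measured in $[\cdot]_r$, with implicit constant independent of $\theta$. In particular,
$$\mu_i^r=\theta^{n\alpha+i-2}\mu_i^{\theta r}+O(e). \tag{3.5}$$

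If $n\alpha+i>2$, this gives $[\mu_i^r]_r\le\frac12[\mu_i^{\theta r}]_{\theta r}+Ce$ for small $\theta$. If $n\alpha+i<2$, it gives $[\mu_i^{\theta r}]_{\theta r}\le\frac12[\mu_i^r]_r+Ce$. In this second case, (2.2) shows that $\mu_i^1$ is bounded and equals its twin. Either way, $\sup_r[\mu_i^r]_r\le Ce$.

Substituting (3.5) into (3.4) yields $\mathsf M\le Ce$, so $\mathsf M$ is bounded once $\theta$ is small. For any other dyadic $r$, apply (3.3) once with a ratio $\theta'\in[\theta^2,\theta]$ for which $\theta'r$ is a power of $\theta$. This proves weak boundedness.

*Step 4: regularity.* We now use only $\|\cdot\|_0$ and track the dependence on $\theta$. Let $s=\alpha-\delta$. We claim that for $j<n$,
$$\hat\psi_j=w_j(\varphi)(y)+O(\theta^s)$$
in the smooth sense in the interior of $Q_{(j-1)}$.

Assume this for smaller indices. Then the $\psi_i$ with $i<j$ are smoothly bounded uniformly in $\theta$. The claim holds in the weak sense by (2.3), because $w_j$ is $s$-Hölder and each $\theta^{i\alpha}w_i'$ is weakly $O(\theta^s)$. By (2.5), every term of $L_{\varphi^\theta}(\hat\psi_j-w_j(\varphi)(y))$ contains a space-time derivative of some $\psi_i$ with $0\le i<j$. These derivatives are $O(\theta^s)$ on $Q_{(j-1)}$, so (R3) proves the claim.

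By (2.6), $\theta^2R_n^\theta$ is now weakly $O(\theta^s)$ on $Q_1$, for all small $\theta$. Thus the Taylor coefficients of $\eta_nR_n$ are bounded in $C^{s-2}$. Locally in time, $G_v$ maps $C^{s-2}$ to $C^s$; by duality this also holds for Banach-valued functions. The description of $G_\varphi$ in (R2) finishes the proof. ∎

### Good scales

Fix $a\in[\alpha/2,\alpha)$ and set
$$\kappa=\min(\alpha,\beta,\gamma_0)/100,\qquad M=\lceil200/\kappa\rceil,\qquad N=\lceil M/\kappa\rceil.$$
Let $X$ be $C^\infty(Q_4)$ with the $C^{m+1/2}$ norm, for a large integer $m$. Fix a lattice $2^{-j}\mathbb Z^{1+d}$ that comes within distance $1/8$ of every point. A *cell* is a pair $(z,r)$ with $r^{-1}z$ in this lattice.

We call $(z,v)$ *$r$-good* if $r\le\bar r$ and the following holds. For all cells of radius $r'\le r$ with centre within distance $10$ of $z$, and all $v'$ with $|v'-v|\le10$,
$$(r')^{n(\alpha-a)}\,[D^kw_n(v')]_{r'}\le1\qquad(n\le N,\ k\le3N+1). \tag{3.6}$$
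The norm here is that of multilinear maps $X^k\to C(Q_4)$. The small deterministic constant $\bar r$ will be decreased finitely many times.

**Proposition 4.** *For each $\nu>0$ there is a random variable $\mathcal K\ge1$, with all moments bounded uniformly in $\varepsilon,\tilde\varepsilon$, such that $(z,v)$ is $r$-good whenever*
$$r\le\mathcal K^{-1}(1+|z|+|v|)^{-\nu}.$$
*For periodic noise, $|z|$ may be replaced by $|t|$.*

*Proof.* Proposition 3 and Kolmogorov's criterion bound all moments of the supremum over $Q_4$, for fixed arguments. Extending the arguments periodically and expanding them in Fourier series bounds the operator norm, provided $m$ is large. The bound for $D^{k+1}w_n$ controls the supremum over $|v-j|\le1$, for $j\in\mathbb Z$. Call the resulting random variable $Z(z,r,j)$, maximised over $n$ and $k$.

Let $s=(\alpha-a)/2$. Summing high moments over cells and over $j$ shows that
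$$Z_*=\sup r^s(1+|z|+|j|)^{-s\nu}Z(z,r,j)$$
has bounded moments. Take $\mathcal K=C(1+Z_*)^{1/s}$. In the periodic case only one spatial period enters the supremum. ∎

From here on the argument is deterministic. Constants are independent of $\varepsilon,\tilde\varepsilon$ and of the realisation, unless marked by a subscript $\varepsilon$.

## 4. A comparison principle

We work in a cell $(z,r)$, near a value $v$ for which $(z,v)$ is $r$-good. In the iterations below, centres and values move by small, geometrically summable amounts, so (3.6) remains available. Functions are written in the coordinates of the current cell.

Put $\varphi^\circ=\varphi-\varphi(0)$ and $Y=C^{m-3/2}(Q_1)$, and let $\|\cdot\|$ be the supremum norm on $Q_1$. We have
$$\|\varphi^\theta\|_X\le\|\varphi\|_X,\qquad\|(\varphi^\theta)^\circ\|_X\le C\theta\|\varphi^\circ\|_X.$$
The map $\mathcal N:X\to Y$ vanishes on constants, and its first two derivatives are bounded on $\{\|\varphi^\circ\|_X\le1\}$.

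A *subcell* of ratio $\theta$ is a cell $(z+ry,\theta r)$ with $Q_{4\theta}(y)\subset Q_1$. Define the truncated series
$$P\varphi=\varphi+\sum_{n=1}^N\sum_{k=0}^N\frac{r^{n\alpha}}{k!}D^kw_n(\varphi(0))[\varphi^\circ,\dots,\varphi^\circ].$$
For a subcell, define $\Psi\varphi$ by the same formula, with leading term $\varphi^\theta$ and with $\psi_n$ in place of $w_n$.

**Lemma 5.** *On $\{\|\varphi^\circ\|_X\le r^\kappa\}$ the following hold, uniformly in $\theta$.*

*(i) The maps $P-\mathrm{id}:X\to C(Q_1)$ and $\Psi-(\cdot)^\theta:X\to X$ are $O(r^a)$, together with their first two derivatives. Also $\|P\varphi-\tilde P\varphi\|\le(\bar\varepsilon/r)^\delta$.*

*(ii) The errors $P'\Psi\varphi-(P\varphi)^\theta\in C(Q_1)$ and $\mathcal N[\Psi\varphi]-\theta^2\mathcal N[\varphi]^\theta\in Y$ are $O(r^M)$, together with their first derivatives in $\varphi$.*

*(iii) For fixed $\varepsilon$ and a fixed realisation, locally uniformly in $z$, the map $P-\mathrm{id}:X\to X$ and its derivative are $O_\varepsilon(r^\alpha)$. Moreover $\|\mathcal E_{r^\alpha}[P\varphi]-\mathcal N[\varphi]\|_Y=O_\varepsilon(r^M)$.*

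*Proof.* We first show, by induction on $j$ and then on $k$, that $r^{j(\alpha-a)}D^k\psi_j(v):X^k\to X$ is bounded for $j\le N$ and $k\le2N+1$. Formulas (2.3) and (3.6) bound the corresponding coefficient of $\hat\psi_j$ in supremum norm. Equation (2.5) and the interior Schauder estimate upgrade this to $C^{m+1/2}$. No derivatives are lost, since $\mathcal N$ is of second order. Together with (3.6), this proves (i).

For (ii), replace $r^\alpha$ by $r^{\alpha-a}\hat\lambda$ in $P$ and $\Psi$, and replace $(\theta r)^\alpha$ by $\theta^\alpha r^{\alpha-a}\hat\lambda$ in $P'$. The two errors become functions of $(\varphi,\hat\lambda)$ with bounded derivatives of order $N+1$. Truncation does not change derivatives of order at most $N$ at the points $(v,0)$, $v\in\mathbb R$. By (2.4) and the chain rule, these derivatives of the errors vanish. Taylor's theorem at $(\varphi(0),0)$, evaluated at $\hat\lambda=r^a$, bounds the errors and their first derivatives by $Cr^{\kappa N}\le Cr^M$.

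For fixed $\varepsilon$, the classical Schauder estimate bounds $D^kw_n(v):X^k\to X$ uniformly in $r$. Then (iii) follows from (2.1) by the same Taylor argument. ∎

Call $\varphi$ *admissible* if $\|\varphi^\circ\|_X\le r^\kappa/4$. Fix a sufficiently small dyadic $\theta_*\le1/32$. By (i), if $\theta\le\theta_*$ and $r$ is small depending on $\theta$, then $\Psi$ maps $\{\|\varphi^\circ\|_X\le r^\kappa\}$ into the admissible profiles of the subcell.

We say that $V$ *$\tau$-touches $f$ from above* at $y_0$ if
$$f\le V+\tau\ \text{ on }Q^-_{1/4}(y_0),\qquad f(y_0)\ge V(y_0)-\tau.$$

**Lemma 6.** *Let $\|\varphi^\circ\|_X\le r^\kappa/2$, and let $\tau/r^\kappa>0$ be sufficiently small. Suppose $P\varphi$ $\tau$-touches a continuous function $f$ from above at $y_0\in Q_{1/8}$. Then there is $q$ with $\|q\|_X\le C\tau$ such that $f\le P(\varphi+q)$ on $Q^-_{1/4}(y_0)$, with equality at some $y_1\in Q^-_{1/8}(y_0)$.*

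*Proof.* Write $y_0=(t_0,x_0)$ and set
$$q_s=\tau\big(s+1000(|x-x_0|^2+t_0-t)\big),\qquad|s|\le2.$$
By Lemma 5(i), $\|P(\varphi+q_s)-P\varphi-q_s\|\le\tau/2$. The maximum of $f-P(\varphi+q_s)$ over $Q^-_{1/4}(y_0)$ is thus positive for $s=-2$ and negative for $s=2$. It vanishes for some $s$ in between. A maximum point $y_1$ then satisfies $1000|y_1-y_0|^2\le7/2$. ∎

The *next cell* at a point $y_1\in Q_{1/4}$ is a subcell of ratio $\theta_*$ whose centre $y$ is within $\theta_*/8$ of $y_1$. It satisfies $Q_{4\theta_*}(y)\subset Q_{1/2}$. In its coordinates, $y_1$ lies in $Q_{1/8}$, and the conclusion of Lemma 6 gives exact touching there.

**Proposition 7.** *There is $c_*>0$ with the following property. Let $\|\varphi^\circ\|_X\le r^\kappa/2$, and let $\mathcal N[\varphi]\ge e\ge r^{M-1}$ on $Q_1$. Let $u$ be continuous, and suppose it solves the equation in (1.3) near every point of $Q^-_{1/4}(y_0)$ where $|u-P\varphi|\le e$. Then $P\varphi$ does not $c_*e$-touch $u$ from above at $y_0\in Q_{1/8}$.*

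*Proof.* Suppose it does. Lemma 6 gives $q$ with $\|q\|_X\le Cc_*e$ such that $P(\varphi+q)$ touches $u$ exactly at $y_1$. For small $c_*$ we have $\mathcal N[\varphi+q]\ge3e/4$.

In the next cell, put $\varphi'=\Psi(\varphi+q)$ and $e'=\theta_*^2e/2$. By Lemma 5(ii), $\mathcal N[\varphi']\ge e'$, and $P'\varphi'$ touches $u$ with tolerance $Cr^M\le c_*e'$. Also $e'\ge(\theta_*r)^{M-1}$. We can therefore repeat the step indefinitely, with
$$r_j=\theta_*^jr,\qquad e_j=(\theta_*^2/2)^je.$$

The test function changes in total by at most $Cc_*\sum_je_j\le e$. So $u$ solves the equation at every exact touching point. At such a point, the classical maximum principle gives $\mathcal E_{r_j^\alpha}[P(\varphi_j+q_j)]\le0$. Lemma 5(iii) then yields $3e_j/4\le C_\varepsilon r_j^M$, which fails for large $j$. ∎

From now on, extend solutions to $t<0$ by $u(t,\cdot)=u_0$.

**Corollary 8.** *Let $W$ be smooth, with $W\ge u$ on $Q_r^-(z_0)$ and equality at $z_0$. Assume that:*

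- *$(z_0,u(z_0))$ is $r$-good;*
- *$W-u\ge r^{\alpha/3}$ on $Q_r^-(z_0)\cap\{t\le0\}$;*
- *the derivatives of $W^{z_0,r}$ of orders $1,\dots,m+1$ are at most $r^{2\kappa}$ on $Q_5$.*

*Then $\min_{Q_{2r}(z_0)}\mathcal N[W]\le Cr^{a-2}$.*

*Proof.* Take a cell $(z,r)$ with $|z-z_0|\le r/8$. Apply Proposition 7 to $\varphi=W^{z,r}$ and $e=Cr^a$, with $C$ so large that $\|P\varphi-\varphi\|\le c_*e$. ∎

The same proofs give the corresponding statements for touching from below.

## 5. A priori bounds

Fix $T$ and $\nu\le1/4$. Constants may now depend on $T$, $\nu$ and $\|u_0\|_{C^\beta}$.

**Lemma 9.** *For $t\le T$ we have $|u(t,x)|\le C\mathcal K^6(1+|x|)^{3\nu}$. For periodic noise, $|u|\le C\mathcal K^6$.*

*Proof.* Let $R^\nu=C_1\mathcal K^2$ with $C_1$ large, and put $\langle x\rangle_R=(R^2+|x|^2)^{1/2}$. For $s\in(0,1]$ let
$$W=(1+t)\big(\langle x\rangle_R^{3\nu}+s\langle x\rangle_R^{3/4}\big).$$
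In the periodic case, replace $\langle x\rangle_R^{3\nu}$ by $R^{3\nu}$.

We have $W\ge u+1$ for $-1/2\le t\le0$, and also for large $|x|$. So if $W>u$ fails on $[0,T]\times\mathbb R^d$, there is a first touching point $z_0$. Choose $r$ with
$$r^{\alpha/3-2}\le\partial_tW(z_0)\le4r^{\alpha/3-2}.$$
Then $r\le2(\partial_tW(z_0))^{-1/2}$. By Proposition 4 and the choice of $R$, the pair $(z_0,W(z_0))$ is $r$-good.

All spatial derivatives of $W$ and of $\partial_tW$ are bounded independently of $R$ and $s$. Hence Corollary 8 applies. But $\mathcal N[W]\ge r^{\alpha/3-2}-C$ on $Q_{2r}(z_0)$, a contradiction. Now let $s\to0$, and argue in the same way from below. ∎

**Lemma 10.** *Suppose $|u|\le\Lambda$ on $Q_2(0,x_0)$, where $\Lambda\ge1$. Let $\rho\le c\Lambda^{-3}$ be dyadic, with $c$ small, and let $(z,u(z))$ be $\rho$-good on that cylinder. Then $|u-u_0(x_0)|\le2\rho^{5\kappa}$ on $Q_\rho(0,x_0)$.*

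*Proof.* On $\{|t|\le\rho^2,\ |x-x_0|\le1\}$ use
$$W=u_0(x_0)+\rho^{5\kappa}+|x-x_0|^2/\rho+\rho^{\alpha/3-2}t.$$
For $t\le0$, Young's inequality gives
$$W-u\ge\rho^{5\kappa}-\rho^{\alpha/3}-C\rho^{\beta/2}\ge\rho^{\alpha/3}.$$
A first touching point must satisfy $|x-x_0|\le\rho^{1/3}$. Near it, $|\nabla W|\le C\rho^{-2/3}$ and $\mathcal N[W]\ge\rho^{\alpha/3-2}-C\rho^{-4/3}$. This contradicts Corollary 8 with $r=\rho$. So $u<W$, which gives the upper bound. The lower bound is symmetric. ∎

**Proposition 11 (Krylov–Safonov estimate).** *Let $Q_R(z_0)\subset\{t>0\}$, and let $(z,u(z))$ be $R$-good on this cylinder. Suppose $\operatorname{osc}_{Q_R(z_0)}u\le\Lambda\le R^{-\kappa}$. Then, with $s=5\kappa$,*
$$\operatorname{osc}_{Q_\rho(z_0)}u\le C(\rho/R)^s\big(\operatorname{osc}_{Q_R(z_0)}u+R^s\big)\qquad(\rho\le R). \tag{5.1}$$
*The constant depends on $\Lambda$ only if $B\ne0$.*

*If in addition $\operatorname{osc}_{Q_\rho(z)}u\le\rho^{4\kappa}$ for all $Q_\rho(z)\subset Q_R(z_0)$, then (5.1) holds for every $s\in(0,a)$, with a constant independent of $\Lambda$.*

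*Proof.* Let $R_z=R-|z-z_0|$ and
$$S=\sup_{z,\ \rho\le R_z}(R_z/\rho)^s\operatorname{osc}_{Q_\rho(z)}u.$$
This is finite because $u$ is smooth. Suppose that $S/(\operatorname{osc}_{Q_R(z_0)}u+R^s)\to\infty$ along a sequence of solutions $u_j$. The regularisation, the realisation and the cylinder may all vary with $j$.

Choose $(z_j,\rho_j)$ attaining at least half the supremum, and let $o_j=\operatorname{osc}_{Q_{\rho_j}(z_j)}u_j$. Then $R_{z_j}/\rho_j\to\infty$ and $\rho_j\to0$, and for large $j$
$$\rho_j^s\le o_j\le\rho_j^{-\kappa}.$$
Put $f_j=(u_j^{z_j,\rho_j}-u_j(z_j))/o_j$. On each bounded set these functions eventually satisfy $\operatorname{osc}_{Q_\rho(y)}f_j\le4\rho^s$. A subsequence converges locally uniformly to a function $f$ on $\mathbb R^{1+d}$, with $|f(y)|\le4|y|^s$ and $\operatorname{osc}_{Q_1}f=1$.

Let a smooth function $q$ touch $f$ strictly from above at some point. Define $W_j$ by $W_j^{z_j,\rho_j}=u_j(z_j)+o_j(q+c_j)$. For suitable constants $c_j\to0$, $W_j$ touches $u_j$ from above at a nearby point.

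Choose dyadic $r_j\asymp\rho_j^{1+\vartheta}$. Take $\vartheta=4\kappa$ for the first assertion and $\vartheta=(a-s)/4$ for the second. In both cases,
$$r_j/\rho_j\to0,\qquad o_jr_j/\rho_j\ll r_j^{2\kappa},\qquad o_j(r_j/\rho_j)^2\gg r_j^a.$$
Corollary 8 applies at scale $r_j$. After division by $o_j\rho_j^{-2}$ it gives
$$\partial_tq-A(W_j):\nabla^2q-o_jB(W_j):\nabla q\otimes\nabla q\le o(1)$$
at points converging to the touching point. The opposite inequality holds for touching from below.

Thus $f$ satisfies the inequalities in (L). We may take $\bar B=0$ if $B=0$, or if $o_j\to0$ along a subsequence. Otherwise $\Lambda$ is fixed and $\liminf o_j>0$, so $f$ is bounded. In every case $f$ is constant, a contradiction.

Under the additional hypothesis, $o_j\to0$. Along a subsequence, $A(W_j)$ converges to a constant matrix. So $f$ is an entire solution of a heat equation with sublinear growth, and again it is constant. ∎

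**Corollary 12.** *For $\ell\ge1$ there is $\rho_*>0$ such that, for $z\in[0,T+1]\times\{|x|\le\ell+1\}$, the pair $(z,u(z))$ is $\rho_*$-good and*
$$\operatorname{osc}_{Q_\rho(z)}u\le\rho^{4\kappa}\qquad(\rho\le\rho_*). \tag{5.2}$$
*The radius $\rho_*$ depends only on $\mathcal K$ and $\ell$, and only on $\mathcal K$ for periodic noise. If $B=0$, then $\rho_*^{-1}\le C(\mathcal K\ell^\nu)^{C_0}$, where $C_0$ depends only on $\kappa$.*

*Proof.* Work on a fixed enlargement of the region. Lemma 9 bounds $|u|$ and its oscillation by $\Lambda=C\mathcal K^6\ell^{3\nu}$. Proposition 4 gives goodness at scale $r_0=c\mathcal K^{-3}\ell^{-\nu}$. For periodic noise the powers of $\ell$ are absent.

Put $R_*=c\min(r_0,\Lambda^{-1/\kappa})$. For $\rho\le R_*$ we have
$$\operatorname{osc}_{Q_\rho(t,x)}u\le C\Lambda(\rho/R_*)^{5\kappa}.$$
For $\rho\ge\sqrt t/2$ this follows from Lemma 10. For smaller $\rho$ it follows from Proposition 11 with $R=\min(\sqrt t/2,R_*)$. Now take $\rho_*=(R_*^{5\kappa}/(C\Lambda))^{1/\kappa}$. ∎

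Lemma 9 proves Theorem 1(a). Corollary 12 gives tightness. Together with the second part of Proposition 11, it gives the rest of Theorem 1(b), since $a<\alpha$ is arbitrary.

## 6. Approximation to high order

For a solution $u$ and a good cell $(z,r)$, define the *defect* of a profile by
$$\operatorname{def}(\varphi)=\|u-P\varphi\|+\|\mathcal N[\varphi]\|_Y.$$
Let $E(z,r)$ be its infimum over admissible $\varphi$ with $|\varphi(0)-u(z)|\le1$. By Lemma 5(ii), applying $\Psi$ increases the defect by at most $Cr^M$. Only the defect on the region covered by the subcell enters this bound.

**Lemma 13.** *Fix $\theta\le\theta_*$, and let $r$ be small depending on $\theta$. Let $\varphi$ be admissible with defect $\Delta\le r^{3\kappa}$. Suppose $E\le e\le r^{3\kappa}$ on all subcells of ratio $\theta$. Then there is $H$ with $\|H\|_X\le C\Delta$ such that the defect of $\varphi+H$, measured on $Q_{1/2}$, is at most*
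$$C\theta^{-2}e_1,\qquad e_1:=e+r^\kappa\Delta+r^M.$$
*The constant $C$ does not depend on $\theta$.*

*Proof.* Put $f=u-P\varphi$, $L=L_{\varphi(0)}$ and $\Delta_1=\Delta+e+r^M$.

*Step 1: local approximation of $f$.* Fix $y\in Q_{3/4}$, and take a subcell of ratio $\theta$ centred within $\theta/8$ of $y$. In it, let $\varphi_1=\Psi\varphi$, and let $\varphi_2$ be admissible with defect at most $e+r^M$. Both profiles are within $Cr^\kappa$ of the constant $\varphi(0)$ in $X$. Hence $g=\varphi_2-\varphi_1$ satisfies
$$\|g\|+\|Lg\|_Y\le C\Delta_1+Cr^\kappa\|g\|_X.$$
By the interior Schauder estimate, the same bound holds for $\|g\|_{C^{m+1/2}(Q_{1/2})}$.

Transport both profiles by $\Psi$ to the next cell at $y$. Their defects grow by at most $Cr^M$. By Lemma 5(i), their new difference satisfies
$$\|g'\|_X\le C\Delta_1+Cr^\kappa\|g\|_X.$$
After $N$ repetitions, the difference is at most $C\Delta_1$ in $X$.

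The final cell has ratio $\bar\theta=\theta\theta_*^N$ relative to the original one. There $P\varphi_1$ agrees with the original $P\varphi$, and $\mathcal N[\varphi_1]$ agrees with $\bar\theta^2\mathcal N[\varphi]$, both up to $Cr^M$. The defect of $\varphi_2$ is at most $e+Cr^M$. Written in the original coordinates, the difference of the two profiles is therefore a smooth function $g_y$ with
$$|f-g_y|\le Ce_1,\qquad|Lg_y+\mathcal N[\varphi]|\le C\bar\theta^{-2}e_1\qquad\text{on }Q_{\bar\theta/2}(y).$$

*Step 2: patching.* Glue the $g_y$ by a partition of unity subordinate to cylinders $Q_{\bar\theta/8}(y)$ with bounded overlap. On overlaps, $|g_y-g_{y'}|\le Ce_1$, and the interior gradient estimate gives $|\nabla(g_y-g_{y'})|\le C\bar\theta^{-1}e_1$. The glued function $g$ therefore satisfies
$$|f-g|\le Ce_1,\qquad|Lg+\mathcal N[\varphi]|\le C\theta^{-2}e_1\qquad\text{on }Q_{3/4}.$$

Solve $LH_0=-\mathcal N[\varphi]$ in $Q_{3/4}$, with $H_0=f$ on the parabolic boundary. The maximum principle gives $|H_0-f|\le C\theta^{-2}e_1$. The interior Schauder estimate gives $\|H_0\|_{C^{m+1/2}(Q_{5/8})}\le C\Delta$.

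Let $H$ be $H_0$ times a cutoff that equals $1$ on $Q_{1/2}$ and is supported in $Q_{5/8}$. On $Q_{1/2}$ we then have $u-P(\varphi+H)=f-H+O(r^a\Delta)$. Also $\mathcal N[\varphi+H]=O(r^\kappa\Delta)$ in $C^{m-3/2}(Q_{1/2})$. ∎

**Proposition 14.** *Let $Q_R(z_0)\subset\{t>0\}$, and let $(z,u(z))$ be $R$-good there. Assume $\operatorname{osc}_{Q_\rho(z)}u\le\rho^{4\kappa}$ on all subcylinders. Then*
$$E(z,r)\le C(r/R)^M$$
*for all cells with $z\in Q_{R/2}(z_0)$ and $r\le R/10$.*

*Proof.* Constant profiles give $E\le2r^{4\kappa}$. Let $S$ be the supremum of $(R_z/r)^ME(z,r)$ over cells with $5r\le R_z$.

We first check that $S<\infty$. For small $r$, set $\varphi_0=u^{z,r}$ and $\varphi_{j+1}=u^{z,r}-(P-\mathrm{id})\varphi_j$. By Lemma 5(iii), $\varphi_N$ is admissible and $\|P\varphi_N-u^{z,r}\|_X=O(r^M)$. Here constants may depend on $\varepsilon$ and $u$. Since $u$ solves the equation, Lemma 5(iii) also gives $\|\mathcal N[\varphi_N]\|_Y=O(r^M)$. So $S$ is finite.

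Now take a cell $(z_1,r_1)$ and put $r=r_1/\theta_*$. If $R_{z_1}\le20r$, its contribution to $S$ is bounded. Otherwise, choose a cell $(z,r)$ with $|z-z_1|\le r/8$. This cell and its subcells have centres $z'$ with $R_{z'}\ge R_{z_1}/2$. Apply Lemma 13 to a nearly optimal profile, and transport the corrected profile to $(z_1,r_1)$. This gives
$$(R_{z_1}/r_1)^ME(z_1,r_1)\le C\theta^{-2}\big(\theta^MS+\bar r^\kappa S+1\big).$$
Choose first $\theta$ and then $\bar r$ small. We obtain $S\le S/2+C$. ∎

## 7. Stability

Let $u$ and $\tilde u$ be solutions for the two regularisations, with initial data $u_0$ and $\tilde u_0$. We first prove a comparison principle for their difference.

**Lemma 15.** *Let $(z,r)$ be a cell with $Q_{5r}(z)\subset\{t>0\}$ and $(z,u(z))$ $r$-good. Suppose that, for $u$, $E(z',r')\le(r')^{11}$ for all cells with $r'\le r$ and $z'\in Q_r(z)$. Let $0<s\le r^{2\kappa}$ and $\bar\varepsilon^\delta\le\min(r,s)^{11}$.*

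*If $\|g\|_X\le s$ and $L_{u(z)}g\ge r^{\kappa/2}s$ on $Q_1$, then $g$ does not $0$-touch $\tilde u-u$ from above at any point of $Q_{1/8}$.*

*Proof.* Suppose it does. Put $r_j=\theta_*^jr$ and $e_j=(\theta_*^2/2)^jr^\kappa s$, so that $e_j\ge r_j^3s$. In nested cells of radii $r_j$ we construct pairs $(\varphi,g)$ such that:

1. $\varphi$ is admissible, $\operatorname{def}(\varphi)\le r_j^{10}$ and $\|g\|_X\le2s$;
2. $\mathcal N[\varphi+g]-\mathcal N[\varphi]\ge e_j$ on $Q_1$;
3. $P(\varphi+g)-P\varphi$ touches $\tilde u-u$ from above at a point of $Q_{1/8}$, with tolerance $c_*e_j/2$.

For $j=0$, take a nearly optimal $\varphi$. Property 2 holds because its left side equals $L_{u(z)}g+O(r^\kappa s)$. Property 3 follows from Lemma 5(i).

Suppose the pair has been constructed at step $j$, and that $r_j^6>s$. Apply Lemma 6 to the profile $\varphi+g$ and the function $\tilde u-u+P\varphi$. This replaces $g$ by $g_1$, with $\|g_1-g\|_X\le Cc_*e_j$. The touching becomes exact, and property 2 holds with $3e_j/4$.

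Lemma 13 with $\theta=\theta_*$ gives $H$ with $\|H\|_X\le Cr_j^{10}$, such that $\varphi+H$ has defect at most $Cr_j^{10+\kappa}$ on $Q_{1/2}$. In the next cell at the touching point, set
$$\varphi'=\Psi(\varphi+H),\qquad g'=\Psi(\varphi+H+g_1)-\varphi'.$$
Then $\operatorname{def}(\varphi')\le r_{j+1}^{10}$. The second-derivative bounds on $P$ and $\mathcal N$, and the first-derivative bounds in Lemma 5(ii), give
$$\begin{aligned}P'(\varphi'+g')-P'\varphi'&=\big(P(\varphi+g_1)-P\varphi\big)^{\theta_*}+O(r_j^{10}s),\\ \mathcal N[\varphi'+g']-\mathcal N[\varphi']&=\theta_*^2\big(\mathcal N[\varphi+g_1]-\mathcal N[\varphi]\big)^{\theta_*}+O(r_j^{10}s).\end{aligned}$$
Since $r_j^{10}s\ll e_{j+1}$, properties 2 and 3 persist. Also $\|g'\|_X\le(1+Cr_j^a)(\|g\|_X+e_j)$. Both $r_j^a$ and $e_j/s$ have small sums, so the norms stay below $2s$.

Stop at the first $j$ with $r_j^6\le s$. Then $e_j\ge r_j^9$, $s\le r_j^{2\kappa}$ and $r_j\ge\min(r,s)$. In particular, $(\bar\varepsilon/r_j)^\delta\le r_j^{10}$. By properties 1 and 2 and Lemma 5(i),
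$$\mathcal N[\varphi+g]\ge\tfrac34e_j,\qquad\big\|\tilde P(\varphi+g)-u-\big(P(\varphi+g)-P\varphi\big)\big\|\le2r_j^{10}.$$
So $\tilde P(\varphi+g)$ touches $\tilde u$ from above with tolerance $\frac34c_*e_j$. This contradicts Proposition 7. ∎

**Proposition 16.** *Assume that $B=0$ or that the noise is periodic. Take $\nu\le\min(1/4,1/(6C_0))$, and put*
$$s_0=\bar\varepsilon^{\delta\kappa/22}+\sup(\tilde u_0-u_0)_+ .$$
*For compact $K\subset[0,T]\times\mathbb R^d$, we have $\tilde u-u\le s_0^{1/2}$ on $K$ once $s_0$ is sufficiently small. The threshold depends only on $K$, $T$, and upper bounds for $\mathcal K$ and for the $C^\beta$ norms of the initial data.*

*Proof.* Let $\ell=2\log(1/s_0)$, and take $\rho_*$ from Corollary 12, valid for both solutions. Put $\Gamma=C_2\rho_*^{-3}$ with $C_2$ large. By the choice of $\nu$,
$$\Gamma\le C(\mathcal K)\,\ell^{1/2}. \tag{7.1}$$
On $[0,T]\times\{|x|\le\ell\}$ consider
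$$W(t,x)=s_0\exp\big(\sqrt{1+|x|^2}+\Gamma t^\vartheta/\vartheta\big),\qquad\vartheta=\kappa/20.$$
We claim that $\tilde u-u<W$ there.

For $t\le s_0^{1/\kappa}$, (5.2) gives $\tilde u-u\le s_0+2s_0^2<W$. For $\ell-1\le|x|\le\ell$ we have $W\ge1/(3s_0)$, which exceeds the bound of Lemma 9. So if the claim fails, there is a first touching point $z_0=(t,x)$, and it satisfies $t>s_0^{1/\kappa}$ and $|x|<\ell-1$.

Choose $r$ with
$$r^{\kappa/3-2}\le\Gamma t^{\vartheta-1}\le4r^{\kappa/3-2},$$
and put $R=\min(\sqrt t/2,\rho_*)$. We have $(1-\vartheta)/(2-\kappa/3)\ge(1+\kappa/10)/2$. Hence, for $C_2$ large and $s_0$ small,
$$s_0^{2/\kappa}\le r\le R^{1+\kappa/10}/10.$$

*Case 1: $W(z_0)\ge r^{3\kappa}$.* By (5.2),
$$W(z_0)=(\tilde u-u)(z_0)\le W(t-r^2,x)+2r^{4\kappa}\le(1-cr^{\kappa/3})W(z_0)+2r^{4\kappa}.$$
This is impossible for small $r$.

*Case 2: $W(z_0)<r^{3\kappa}$.* Take a cell $(z,r)$ with $|z-z_0|\le r/8$, and put $g=W^{z,r}$ and $s=2W(z_0)$. The time derivative of $\log g$ is comparable to $r^{\kappa/3}$. Its higher time derivatives are $O(r^{\kappa/3})$, and its spatial derivatives are $O(r)$. Hence $\|g\|_X\le s$ and $L_{u(z)}g\ge r^{\kappa/2}s$.

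For $r'\le r$ we have $r'/R\le(r')^{\kappa/11}$. So Proposition 14 and the choice of $M$ give $E(z',r')\le(r')^{11}$ for $z'\in Q_r(z)$. Finally,
$$\bar\varepsilon^\delta\le s_0^{22/\kappa}\le\min(r,s)^{11}.$$
This contradicts Lemma 15, and the claim follows.

By (7.1), on $K$ we obtain
$$\tilde u-u\le Cs_0\exp\big(C(\mathcal K)\sqrt{\log(1/s_0)}\big)\le s_0^{1/2}.\qquad∎$$

**Proof of Theorem 1(c).** Apply Proposition 16 with $\tilde u_0=u_0$, and again with the two solutions exchanged. The variables $\mathcal K$ are bounded in probability, uniformly in both regularisations. Therefore
$$\sup_{\tilde\varepsilon\le\varepsilon}\mathbb P\big(\|u_\varepsilon-\tilde u_{\tilde\varepsilon}\|_{C(K)}>\varepsilon^{\delta\kappa/44}\big)\longrightarrow0\qquad(\varepsilon\to0).$$
This gives convergence in probability at a polynomial rate, and independence of the mollifier. Part (a) upgrades the convergence to $L^p$. Applying Proposition 16 to two different initial data and letting $\bar\varepsilon\to0$ gives continuity and order preservation. ∎
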